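\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hmarginratio={1:1},textwidth=400pt,tmargin=1.2in,bmargin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\frakc}{\mathfrak{c}}
\newcommand{\frakwmlur}{\mathfrak{wmlur}}
\newcommand{\fraksc}{\mathfrak{sc}}
\newcommand{\frakskk}{\mathfrak{skk}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\aA}{\mathcal{A}}
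\newcommand{\bB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\jJ}{\mathcal{J}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\ZFC}{\textup{\textsf{ZFC}}}
\newcommand{\PFA}{\textup{\textsf{PFA}}}
\newcommand{\CH}{\textup{\textsf{CH}}}
\newcommand{\MA}{\textup{\textsf{MA}}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\io}{\in\omega}
\newcommand{\seq}[2]{\langle#1\colon\ #2\rangle}
\newcommand{\trnorm}[1]{{\left|\kern-0.17ex\left|\kern-0.17ex\left|#1\right|\kern-0.17ex\right|\kern-0.17ex\right|}}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cl}{cl}

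\begin{document}

\title{Small Banach spaces with and without nice renormings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that under the Proper Forcing Axiom every Banach space of density $\omega_1$ has an equivalent locally uniformly rotund norm, and that this statement is equiconsistent with an inaccessible cardinal. In the other direction, $\non(\mM)=\non(\nN)=\omega_1$ yields a Grothendieck space $C(K)$ of density $\omega_1$ with neither a strictly convex nor a sequentially Kadets--Klee renorming, and \ZFC\ alone yields a space $C(K)$ of density at most $\omega_3$ with no such renormings.
\end{abstract}

\maketitle

\section{Introduction}

Three properties of norms are studied in this paper. The norm of a real Banach space $X$ with unit sphere $S_X$ is called:
\begin{itemize}[itemsep=1mm]
\item \textit{strictly convex}, if $S_X$ contains no non-trivial segment,
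\item \textit{sequentially Kadets--Klee} (\textit{SKK}), if every sequence in $S_X$ converging weakly to a point of $S_X$ converges in norm,
\item \textit{locally uniformly rotund} (\textit{LUR}), if $x,x_n\in S_X$ and $\|x+x_n\|\to2$ imply $\|x-x_n\|\to0$.
\end{itemize}
The last property implies the other two, and all three pass to subspaces.

Separable spaces have LUR renormings, whereas $\ell_\infty/c_0$, a space of density $\frakc$, has no strictly convex renorming (Bourgain \cite{Bou80}) and no SKK renorming. Garbuli\'nska and Kubi\'s \cite[Section 7]{GK11} asked whether \ZFC\ provides a space of density $\omega_1$ without a strictly convex renorming. Manev, Sobota, and Zdomskyy \cite{MSZ26} consider the following version of the problem, which they attribute to Avil\'es.

\begin{question*}
Is there a Banach space of density $\omega_1$ on which no equivalent norm is strictly convex and no equivalent norm is SKK?
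\end{question*}

The answer is positive under the Continuum Hypothesis (\CH). A Suslin line gives a space $C(K)$ of density $\omega_1$ without strictly convex renormings \cite{HJNR00}. The main theorem of \cite{MSZ26} says that a positive answer is consistent with $\omega_1<\frakc$, the example being a space $C(K)$ which is moreover \textit{Grothendieck}, i.e. weak* null sequences in its dual are weakly null. The model used there is the side-by-side Sacks extension of a model of \CH. It is left open in \cite{MSZ26} whether any extra set-theoretic assumption is needed.

The closest result of the opposite kind seems to be due to Todor\v{c}evi\'c \cite{Tod06}. His work shows that under the Proper Forcing Axiom (\PFA) every Banach space of density $\omega_1$ admits an operator into $c_0(\omega_1)$ with non-separable range, and has an uncountable biorthogonal system. Such an operator may have a large kernel, so it does not give a strictly convex norm on the whole space.

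We show that Question is independent of \ZFC, relative to an inaccessible cardinal. We also derive the example of \cite{MSZ26} from the values of two standard cardinal characteristics: the least sizes $\non(\mM)$ of a non-meager set and $\non(\nN)$ of a non-null set of reals.

\begin{maintheorem*}\leavevmode
\begin{enumerate}[(1),itemsep=1mm]
\item Under \PFA, every Banach space of density $\omega_1$ has a LUR renorming and admits a bounded linear injection into $c_0(\omega_1)$.
\item The conclusion of \textup{(1)} is equiconsistent with the existence of an inaccessible cardinal. So is the statement that every Banach space of density $\omega_1$ has a strictly convex renorming.
\item In \ZFC, there is a compact space $K$ such that $C(K)$ has density at most $\min\{\non(\mM),\omega_3\}$ and has neither a strictly convex nor an SKK renorming.
\item If $\non(\mM)=\non(\nN)=\omega_1$, then there is a Grothendieck space $C(K)$ of density $\omega_1$ with neither a strictly convex nor an SKK renorming.
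\end{enumerate}
\end{maintheorem*}

The hypothesis of (4) holds in the model of \cite{MSZ26}, so (4) contains the main theorem of that paper. Items (1) and (3) answer \cite[Questions 5.4, 5.5, and 5.7]{MSZ26}. By (1), the cardinal $\omega_3$ in (3) cannot be lowered to $\omega_1$; we do not know whether it can be lowered to $\omega_2$.

For (1) we force with finite conditions, using Todor\v{c}evi\'c's method of models as side conditions \cite{Tod84}, with decorations as in Neeman \cite{Nee14}. The difficulty is to choose the functionals allowed in a condition: they must be few enough for the forcing to be proper, yet numerous enough to separate points. The main new tool, Lemma \ref{lemma:projection}, makes this choice in an arbitrary Banach space. It takes the kernel of a minimal idempotent in a compact semigroup of operators on $X^*$ determined by a countable elementary submodel. The examples in (2)--(4) rest on Haydon's analysis of renormings on trees \cite{Hay90,Hay99}.

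\section{Preliminaries}

All Banach spaces are real. The dual $X^*$ carries the weak* topology and its finite powers carry the product topology; closures of subsets of $(X^*)^k$ refer to these topologies. The closed unit ball of $X^*$ is $B_{X^*}$. Maps $X^*\to X^*$ act on tuples coordinatewise.

For a Boolean algebra $\aA$, we write $St(\aA)$ for its Stone space and $[A]$ for the clopen set given by $A\in\aA$. If $\mu$ is a Radon measure on $St(\aA)$, then $\mu(A)$ means $\mu([A])$. For an infinite subalgebra $\aA\sub\wp(\Omega)$ we identify $C(St(\aA))$ with the closed span of $\{\chi_A\colon A\in\aA\}$ in $\ell_\infty(\Omega)$. Its density is $|\aA|$.

We need the following characterization, due to Molt\'o, Orihuela, and Troyanski \cite{MOT97}; see also \cite{Raj99} and \cite[Chapter 1]{MOTV09}.

\begin{theorem}\label{theorem:MOT}
A Banach space $X$ has a LUR renorming if and only if for every $\eps>0$ one can write $X=\bigcup_{n\io}Y_n$ so that each $x\in Y_n$ lies in an open half-space $H$ with $\diam(H\cap Y_n)<\eps$.
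\end{theorem}

The next fact is the existence of minimal idempotents, see \cite[Theorem 1.59 and Corollary 2.6]{HS12}.

\begin{theorem}\label{theorem:idempotent}
Let $\tT$ be a non-empty semigroup with a compact Hausdorff topology in which $\psi\mapsto\psi\phi$ is continuous for every $\phi\in\tT$. Then there is an idempotent $P\in\tT$ such that $P\tT P$ is a group with identity $P$.
\end{theorem}

\subsection{Set-theoretic tools}

A poset $\PP$ is \textit{proper} if the following holds for all large regular $\lambda$ and all countable $M^*\prec H_\lambda$ containing $\PP$ and some fixed parameters: each $p\in\PP\cap M^*$ has an extension $p^+$ such that, for every dense $D\in M^*$, every $q\le p^+$ is compatible with an element of $D\cap M^*$. The axiom \PFA\ says that any $\omega_1$ dense subsets of a proper poset are met by a filter. For iterations of proper posets see \cite{Abr10}, and for cardinal characteristics see \cite{Bla10}.

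The following \ZFC\ result is a special case of Shelah's theorem on the approachability ideal \cite[Section 4]{She91}; see also \cite[Section 3]{Eis10}.

\begin{theorem}\label{theorem:shelah}
There are a sequence $\seq{a_\xi}{\xi<\omega_3}$ and a stationary set $S\sub\omega_3$ such that every $\delta\in S$ has a cofinal subset $A_\delta$ of order type $\omega_1$ all of whose proper initial segments belong to $\{a_\xi\colon\xi<\delta\}$.
\end{theorem}

\section{Technical lemmas}

Everything in this section is proved in \ZFC. The first three subsections prepare the renorming theorem and the last two prepare the examples.

\subsection{An auxiliary notion for norms}

\begin{definition}
A \textit{$c_0$-resolution} of a Banach space $X$ consists of an increasing sequence $\seq{X_\alpha}{\alpha<\omega_1}$ of separable closed subspaces and of functionals $f_{\alpha,n}\in B_{X^*}$ ($\alpha<\omega_1$, $n\io$) such that:
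\begin{enumerate}[label=(R\arabic*),itemsep=1mm]
\item $X_0=\{0\}$, and $\bigcup_{\alpha<\gamma}X_\alpha$ is dense in $X_\gamma$ for limit $\gamma$,
\item $\seq{f_{\alpha,n}(x)}{\alpha<\omega_1}\in c_0(\omega_1)$ for all $x\in X$ and $n\io$,
\item $X_\gamma=\bigcap\{\ker f_{\alpha,n}\colon\gamma\le\alpha<\omega_1,\ n\io\}$ for all $\gamma<\omega_1$.
\end{enumerate}
\end{definition}

The next lemma is an instance of the transfer technique of \cite{MOTV09}. We give a direct argument.

\begin{lemma}\label{lemma:LUR}
A Banach space with a $c_0$-resolution has a LUR renorming and admits a bounded linear injection into $c_0(\omega_1)$.
\end{lemma}
\begin{proof}
Order $\Gamma=\omega_1\times\omega$ lexicographically and put $Jx(\alpha,n)=2^{-n}f_{\alpha,n}(x)$. By (R2), $J$ is a bounded operator into $c_0(\Gamma)$. It is injective by (R3) for $\gamma=0$.

Fix $\eps>0$ and dense sequences $\seq{z_{\alpha,k}}{k\io}$ in the spaces $X_{\alpha+1}$. Let $x\neq0$. The set $I=\{\alpha\colon Jx(\alpha,n)\neq0\text{ for some }n\}$ is countable and non-empty. By (R3), $x\in X_\gamma$ for $\gamma=\sup\{\alpha+1\colon\alpha\in I\}$. Hence, by (R1), there are $\xi(x)=(\alpha,n)\in\Gamma$ and $k\io$ with
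\[Jx(\xi(x))\neq0\quad\text{and}\quad\|x-z_{\alpha,k}\|<\eps/3.\]
Set
\[F(x)=\big\{\zeta\in\Gamma\colon|Jx(\zeta)|\ge|Jx(\xi(x))|\big\},\qquad\sigma(x)=\sum_{\zeta\in F(x)}|Jx(\zeta)|.\]
Since $Jx\in c_0(\Gamma)$, the set $F(x)$ is finite and there are rationals $\eta>0$ and $q$ such that
\[|Jx(\zeta)|\le|Jx(\xi(x))|-\eta\ \text{ for }\zeta\notin F(x),\qquad q<\sigma(x)<q+\eta.\]
Let the \textit{type} of $x$ consist of $k$, $\eta$, $q$, $|F(x)|$, and the position of $\xi(x)$ in $F(x)$. There are countably many types.

The open half-space
\[H=\Big\{y\in X\colon\sum_{\zeta\in F(x)}\sgn(Jx(\zeta))\,Jy(\zeta)>q\Big\}\]
contains $x$. Let $y\in H$ have the same type as $x$. If $F(y)\neq F(x)$, then, as these sets have equal size,
\[\sum_{\zeta\in F(x)}|Jy(\zeta)|\le\sigma(y)-\eta<q,\]
which is impossible. So $F(y)=F(x)$, whence $\xi(y)=\xi(x)$ and $\|y-z_{\alpha,k}\|<\eps/3$. Theorem \ref{theorem:MOT} now applies to the partition of $X$ into $\{0\}$ and the sets of vectors of a given type.
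\end{proof}

\subsection{Auxiliary projections on dual spaces\label{sec:projections}}

Fix a Banach space $X$, a regular cardinal $\theta$ so large that $X$ and all the sets $\wp((X^*)^k)$ belong to $H_\theta$, and a well-ordering $\lhd$ of $H_\theta$. By a \textit{model} we mean a countable $M\prec(H_\theta,\in,\lhd)$ with $X\in M$. We write $X_M$ for the closed linear span of $X\cap M$ and $X_M^\perp$ for its annihilator in $X^*$.

For $A\sub(X^*)^k$, let $\cl_\omega A$ be the union of the closures of all countable subsets of $A$. If $A$ belongs to a model $M$, then so does $\cl_\omega A$, and
\[\tag{$*$}\overline{(\cl_\omega A)\cap M}=\overline{A\cap M}\sub\cl_\omega A.\]
Indeed, a point of $(\cl_\omega A)\cap M$ lies in the closure of a countable set $B\sub A$ with $B\in M$, and then $B\sub M$.

\begin{lemma}\label{lemma:projection}
For every model $M$ there is a linear projection $P\colon X^*\to X^*$ with $\|P\|\le1$ such that:
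\begin{enumerate}[(i),itemsep=1mm]
\item $P[A]\sub\overline{A\cap M}$ whenever $k\io$, $A\sub(X^*)^k$, and $A\in M$,
\item $Pf=f$ for $f\in X^*\cap M$, and $\ker P\sub X_M^\perp$,
\item for every $x\in X$ there is $f\in B_{X^*}\cap\ker P$ with $f(x)=\frac12\dist(x,X_M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $A$ ranges over those subsets of finite powers of $X^*$ which belong to $M$. Consider two families of maps $\phi\colon X^*\to X^*$:
\[\sS=\big\{\phi\colon\ \phi[A]\sub\cl_\omega A\text{ for all }A\big\},\qquad\tT=\big\{\phi\colon\ \phi[A]\sub\overline{A\cap M}\text{ for all }A\big\}.\]
By ($*$) we have $\tT\sub\sS$, and $\psi\phi\in\tT$ whenever $\psi\in\tT$ and $\phi\in\sS$. In particular, $\tT$ is a semigroup under composition.

Each $\phi\in\sS$ maps every closed set $A\in M$ into itself. Apply this to the graph of addition and to the balls of rational radii centered at $0$. It follows that $\phi$ is additive and $\|\phi f\|\le\|f\|$ for all $f$, so $\phi$ is a linear contraction. Applying it to singletons and to the sets $\{f\colon a\le f(y)\le b\}$, with $y\in X\cap M$ and $a,b\in\Q$, we get
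\[\tag{1}\phi f=f\ \text{ for }f\in X^*\cap M,\qquad f-\phi f\in X_M^\perp\ \text{ for }f\in X^*.\]
Put $m_f=\lceil\|f\|\rceil$. Then $\tT$ is a closed subset of the compact space $\Pi=\prod_{f\in X^*}m_fB_{X^*}$, and $\psi\mapsto\psi\phi$ is continuous on $\tT$ for each $\phi\in\tT$.

\medskip
\noindent\textit{Claim.} Let $x\in X$ and let $N\supseteq M\cup\{x\}$ be a model. There is $\phi\in\Pi$ such that $\phi[A]\sub\overline{A\cap N}$ for all $A\in M$, and $(\phi g)(x)=0$ for all $g\in X_M^\perp$.
\medskip

Each of the requirements ``$\phi\bar e\in\overline{A\cap N}$'', where $\bar e\in A\in M$, and ``$(\phi g)(x)=0$'', where $g\in X_M^\perp$, defines a closed subset of $\Pi$. So it is enough to satisfy finitely many of them. Let $f_1,\ldots,f_k$ be the distinct functionals occurring in these requirements, and let $(\bar e_j,A_j)$, $j<l$, be the pairs occurring in those of the first kind. Put $I=\{i\colon f_i\in X_M^\perp\}$.

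Let $A'$ be the set of all $\bar h\in\prod_{i=1}^km_{f_i}B_{X^*}$ such that, for each $j<l$, replacing every $f_i$ by $h_i$ in $\bar e_j$ gives an element of $A_j$. This set is definable from $X$, the sets $A_j$, and finitely many integers, so $A'\in M$. Also, $(f_1,\ldots,f_k)\in A'$. We have
\[\tag{2}\forall y\in X\ \exists\bar h\in A'\ \forall i\in I\colon\ h_i(y)=0.\]
Otherwise, by elementarity, (2) would fail for some $y\in X\cap M$; but for such $y$ the tuple $(f_1,\ldots,f_k)$ is a witness. Now use (2) for $y=x$. As $A',x\in N$, there is a witness $\bar h\in N$. Setting $\phi f_i=h_i$, and $\phi f=0$ for all other $f$, we satisfy the given requirements. This proves the claim.

\medskip

For $x=0$ and $N=M$ the claim shows that $\tT\neq\emptyset$. Let $P\in\tT$ be given by Theorem \ref{theorem:idempotent}. It is a linear projection of norm at most $1$ satisfying (i), and (ii) follows from (1).

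To prove (iii), fix $x\in X$ and take $\phi$ from the claim, for any model $N\supseteq M\cup\{x\}$. Since $N$ is countable, $\phi\in\sS$. Thus $P\phi\in\tT$, and $P\phi P=P(P\phi)P$ belongs to the group $P\tT P$. Let $\psi$ be its inverse there. As $P\psi=\psi$, we obtain
\[P\phi\psi=P.\]
By the Hahn--Banach theorem there is $g\in X_M^\perp\cap B_{X^*}$ with $g(x)=\dist(x,X_M)$. By (1), $\psi g\in X_M^\perp$, and so $(\phi\psi g)(x)=0$. Therefore $f=\frac12(g-\phi\psi g)$ is as required.
\end{proof}

Let $P_M$ be the $\lhd$-least projection as in Lemma \ref{lemma:projection}, and put
\[Z_M=B_{X^*}\cap\ker P_M.\]
If $M\in N$ are models, then $M\sub N$ and $P_M,Z_M\in N$. We also set $X_\emptyset=\{0\}$, $P_\emptyset=0$, and $Z_\emptyset=B_{X^*}$. Items (ii) and (iii) then hold for $M=\emptyset$ too.

\subsection{Forcing lemmas for renormings}

Keep the objects of Section \ref{sec:projections}. The poset $\PP_X$ consists of all triples $p=(\cC_p,w_p,E_p)$ such that:
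\begin{itemize}[itemsep=1mm]
\item $\cC_p$ is a finite $\in$-chain whose first element is $\emptyset$ and whose other elements are models,
\item $w_p$ is a finite partial function from $\cC_p\times\omega$ to $H_\theta$, and $w_p(N,n)\in N'$ whenever $(N,n)\in\dom w_p$ and $N\in N'\in\cC_p$,
\item $E_p$ is a finite subset of $X\times\omega$.
\end{itemize}
For $(N,n)\in\dom w_p$ put $f_p(N,n)=w_p(N,n)$ if this value lies in $Z_N$, and $f_p(N,n)=0$ otherwise. We declare $q\le p$ if $\cC_q\supseteq\cC_p$, $w_q\supseteq w_p$, $E_q\supseteq E_p$, and
\[|f_q(N,n)(x)|<1\quad\text{whenever }(x,n)\in E_p\text{ and }(N,n)\in\dom w_q\sm\dom w_p.\]
This relation is a partial order.

\begin{lemma}\label{lemma:proper}
The poset $\PP_X$ is proper.
\end{lemma}
\begin{proof}
Let $M^*\prec H_\lambda$ be countable with $X,H_\theta,\lhd,\PP_X\in M^*$, and let $p\in\PP_X\cap M^*$. Then $M=M^*\cap H_\theta$ is a model containing $p$, and $p^+=(\cC_p\cup\{M\},w_p,E_p)$ is a condition extending $p$. Fix a dense set $D\in M^*$ and $q\le p^+$. Extending $q$, we may assume that $q\in D$.

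Put $\cC^0=\cC_q\cap M$ and $w^0=w_q{\restriction}(\cC^0\times\omega)$; both belong to $M$. Enumerate $\dom w_q\sm\dom w^0$ as $(N_i,n_i)$, $i<k$, and let $f_i=f_q(N_i,n_i)$. Let $A$ be the set of all $\bar h\in(X^*)^k$ for which there is $r\in D$ such that:
\begin{itemize}[itemsep=1mm]
\item $\cC^0$ is an initial segment of $\cC_r$ and $w_r{\restriction}(\cC^0\times\omega)=w^0$,
\item $\dom w_r\sm\dom w^0$ can be enumerated as $(N_i',n_i)$, $i<k$, with $f_r(N_i',n_i)=h_i$.
\end{itemize}
Then $A\in M^*\cap H_\theta=M$, and $q$ witnesses that $\bar f=\seq{f_i}{i<k}\in A$.

List $\cC_q\sm\cC^0$ as $M=M_0\in\ldots\in M_l$. The projection $P_{M_j}$ annihilates each $f_i$ with $N_i=M_j$. It fixes each $f_i$ with $N_i\in M_j$, because such $f_i$ belongs to $M_j$. Consequently,
\[P_{M_0}P_{M_1}\cdots P_{M_l}\bar f=\bar0.\]
Since $A\in M_j$, Lemma \ref{lemma:projection}(i) and ($*$) show that each $P_{M_j}$ maps $\cl_\omega A$ into itself. So $\bar0\in(\cl_\omega A)\cap M\sub\overline{A\cap M}$. Hence there is $\bar h\in A\cap M$ such that
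\[\tag{1}|h_i(x)|<1\quad\text{for all }i<k\text{ and }(x,n)\in E_q.\]
By elementarity, some $r\in D\cap M^*$ witnesses that $\bar h\in A$. Note that $r\in M$.

Put $s=(\cC_r\cup\cC_q,w_r\cup w_q,E_r\cup E_q)$. Its first coordinate is the chain $\cC_r$ followed by $M_0,\ldots,M_l$. The functions $w_r$ and $w_q$ overlap exactly in $w^0$, and all values of $w_r$ lie in $M$. Thus $s$ is a condition. By (1), $s\le q$. Finally, if $(x,n)\in E_r$, then $x\in M$, and $f_i(x)=0$ for all $i<k$ because $f_i\in Z_{N_i}\sub X_M^\perp$. So $s\le r$ as well.
\end{proof}

In a generic extension of the ground model $V$, the space $X$ is still a normed vector space over $\Q$, and its completion $\widehat X$ is a real Banach space. We identify each $f\in(X^*)^V$ with its continuous extension to $\widehat X$.

\begin{lemma}\label{lemma:generic}
Assume that $X$ has a dense $\Q$-linear subspace $Y$ of size $\omega_1$. There is a family $\dD$ of at most $\omega_1$ dense subsets of $\PP_X$ with the following property. Let $W$ be $V$ or a generic extension of $V$ preserving $\omega_1$. If $W$ contains a filter $G\sub\PP_X$ meeting all members of $\dD$, then in $W$ the space $\widehat X$ has a $c_0$-resolution.
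\end{lemma}
\begin{proof}
Work first in $V$, and fix a surjection $e_N\colon\omega\to N$ for each model $N$. The family $\dD$ consists of the following sets.
\begin{itemize}[itemsep=1mm]
\item For $y\in Y$ and $n\io$, the set $D_{y,n}$ of all $p$ with $y\in\bigcup\cC_p$ and $(y,n)\in E_p$.
\item For $\delta<\omega_1$ and $j\io$, the set $D'_{\delta,j}$ of all $p$ such that either no $q\le p$ has a model $N\in\cC_q$ with $N\cap\omega_1=\delta$, or there is such a model $N\in\cC_p$ and $e_N(j)=w_p(N',n)$ for some $N'\in\cC_p\cap N$ and $n\io$.
\end{itemize}
To extend $p$ into $D_{y,n}$, add a model containing $p$ and $y$, and add $(y,n)$ to $E_p$. To see that $D'_{\delta,j}$ is dense, we may assume that $\cC_p$ contains a model $N$ with $N\cap\omega_1=\delta$. Let $N'$ be its predecessor in $\cC_p$, pick $n$ occurring neither in $E_p$ nor in $\dom w_p$, and assign the value $e_N(j)$ to $(N',n)$.

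Now work in $W$; the objects $P_N$ and $Z_N$ remain those computed in $V$. The set $\bigcup_{p\in G}\cC_p$ is an $\in$-chain of countable sets which covers $Y$ and on which $N\mapsto N\cap\omega_1$ is strictly increasing. So it has an increasing enumeration $\seq{N_\alpha}{\alpha<\omega_1}$, with $N_0=\emptyset$. Let $w=\bigcup_{p\in G}w_p$. Whenever defined, $w(N_\beta,n)$ belongs to $N_{\beta+1}$. By the sets $D'_{\delta,j}$,
\[\tag{1}\text{each element of }N_\alpha\text{ equals }w(N_\beta,n)\text{ for some }\beta<\alpha\text{ and }n\io.\]
In particular, $N_\alpha=\bigcup_{\beta<\alpha}N_\beta$ for limit $\alpha$.

Write $P_\alpha=P_{N_\alpha}$ and $Z_\alpha=Z_{N_\alpha}$, and let $X_\alpha$ be the closed span of $X\cap N_\alpha$ in $\widehat X$. Then (R1) holds. Put $f_{\alpha,n}=w(N_\alpha,n)$ if this value is defined and lies in $Z_\alpha$, and $f_{\alpha,n}=0$ otherwise.

If $p\in G\cap D_{y,n}$, then $|f_{\alpha,n}(y)|<1$ unless $(N_\alpha,n)$ is in the finite set $\dom w_p$. As $Y$ is dense and closed under rational multiples, and $\|f_{\alpha,n}\|\le1$, we get (R2).

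It remains to verify (R3). The inclusion ``$\sub$'' follows from Lemma \ref{lemma:projection}(ii). By the same item, no non-zero element of $Z_\alpha$ lies in $N_\alpha$. So (1), applied to $N_{\alpha+1}$, gives
\[\tag{2}Z_\alpha\cap N_{\alpha+1}\sub\{f_{\alpha,n}\colon n\io\}\cup\{0\}.\]
Fix $\gamma<\omega_1$ and $x\in\widehat X$ such that $f_{\alpha,n}(x)=0$ for all $\alpha\ge\gamma$ and $n\io$. We show by induction on $\alpha>\gamma$ that
\[\tag{3}f(x)=0\quad\text{for all }f\in Z_\gamma\cap N_\alpha.\]
For $\alpha=\gamma+1$ this follows from (2), and limit steps follow from the continuity of the chain. Assume (3) for some $\alpha>\gamma$, and let $f\in Z_\gamma\cap N_{\alpha+1}$. Since $Z_\gamma\in N_\alpha$, Lemma \ref{lemma:projection}(i) shows that, in $V$, the functional $P_\alpha f$ lies in the closure of $Z_\gamma\cap N_\alpha$. Hence for each $y\in Y$ we have
\[|(P_\alpha f)(y)|\le\sup\big\{|h(y)|\colon h\in Z_\gamma\cap N_\alpha\big\}\le\|y-x\|,\]
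and so $(P_\alpha f)(x)=0$. Moreover, $\frac12(f-P_\alpha f)\in Z_\alpha\cap N_{\alpha+1}$, so this functional vanishes at $x$ by (2). Thus $f(x)=0$, which completes the induction.

Finally, let $y\in Y$ and pick $\alpha>\gamma$ with $y\in N_\alpha$. By Lemma \ref{lemma:projection}(iii) and elementarity, some $f\in Z_\gamma\cap N_\alpha$ satisfies $f(y)=\frac12\dist(y,X_\gamma)$. By (3), $f(y)\le\|y-x\|$, and therefore $\dist(x,X_\gamma)\le3\|y-x\|$. As $Y$ is dense, $x\in X_\gamma$.
\end{proof}

\subsection{Auxiliary notions for trees}

A \textit{tree} is a poset $T$ in which each set $\hat t=\{s\colon s\le t\}$ is well-ordered. An \textit{$\omega_1$-branch} is a downward closed chain of order type $\omega_1$. Let $\aA_T$ be the subalgebra of $\wp(T)$ generated by the sets $\hat t$. We consider two properties of $T$, in which $\rho$ ranges over all bounded non-decreasing functions $T\to\R$.
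\begin{enumerate}[(A),itemsep=1mm]
\item Every $\rho$ is constant on some non-empty set $U\sub T$ such that each element of $U$ lies below two incomparable elements of $U$.
\item For every $\rho$, some $t\in T$ has infinitely many immediate successors $u$ with $\rho(u)=\rho(t)$.
\end{enumerate}

The following lemma is essentially due to Haydon \cite{Hay99}. We include the proof, since our trees need not be Hausdorff and we need the sequential version of the Kadets--Klee property.

\begin{lemma}\label{lemma:haydon}
If $T$ has \textup{(A)}, then $C(St(\aA_T))$ has no strictly convex renorming. If $T$ has \textup{(B)}, then $C(St(\aA_T))$ has no SKK renorming.
\end{lemma}
\begin{proof}
Put $e_t=\chi_{\hat t}$ and let $C_t$ be the closed convex hull of $\{e_u\colon u\ge t\}$. Each $z\in C_t$ takes values in $[0,1]$, has $z(t)=1$, and agrees with $e_t$ outside the cone $\{u\colon u\ge t\}$. Cones of incomparable nodes are disjoint. Given an equivalent norm $\trnorm{\,\cdot\,}$, the function
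\[\rho(t)=\inf\big\{\trnorm{z}\colon z\in C_t\big\}\]
is positive, bounded, and non-decreasing.

Assume that $\rho$ has the constant value $c$ on a set $U$ as in (A), and let $t\in U$. Choose nodes $t_\sigma\in U$, for $\sigma\in\{0,1\}^{<\omega}$, so that $t_\emptyset=t$ and $t_{\sigma0},t_{\sigma1}$ are incomparable and above $t_\sigma$. The sets $L_n=2^{-n}\sum_{|\sigma|=n}C_{t_\sigma}$ form a decreasing sequence of subsets of $C_t$. By disjointness of cones, $L_n$ has $\|\cdot\|_\infty$-diameter at most $2^{-n}$. By convexity of the norm, there is $z_n\in L_n$ with $\trnorm{z_n}<c+2^{-n}$. The limit $y_t=\lim_nz_n$ belongs to $C_t$, and so $\trnorm{y_t}=c$. If now $u,v\in U$ are incomparable and above $t$, then $y_u\neq y_v$, and their midpoint lies in $C_t$ and hence has norm $c$. So the norm is not strictly convex.

Assume that $t$ has distinct immediate successors $t_n$, $n\io$, with $\rho(t_n)=\rho(t)$. Pick $z_n\in C_{t_n}$ with $\trnorm{z_n}\to\rho(t)$. The vectors $z_n-e_t$ are disjointly supported and have supremum norm $1$, so they converge to $0$ weakly but not in norm. Since
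\[\rho(t)\le\trnorm{e_t}\le\lim_n\trnorm{z_n}=\rho(t),\]
normalizing the vectors $z_n$ and $e_t$ shows that the norm is not SKK.
\end{proof}

\begin{lemma}\label{lemma:branches}
Let $\bB$ be a family of $\omega_1$-branches of $T$, and let $\jJ$ be a proper ideal on $\bB$ containing all singletons. Assume that every choice function defined on a subfamily of $\bB$ not in $\jJ$ is constant on a subfamily not in $\jJ$. Then $T$ has \textup{(A)}.
\end{lemma}
\begin{proof}
A non-decreasing function $\rho\colon T\to\R$ is eventually constant on each $\omega_1$-branch. So there are $t\in T$ and $\bB'\notin\jJ$ such that each $b\in\bB'$ contains $t$ and $\rho$ is constant on $b$ from $t$ on. Put
\[U=\big\{u\ge t\colon\{b\in\bB'\colon u\in b\}\notin\jJ\big\}.\]
Then $t\in U$ and $\rho$ is constant on $U$. By the assumption, the family $\bB''$ of those $b\in\bB'$ which contain a node $u\ge t$ outside $U$ belongs to $\jJ$. Hence each $u\in U$ lies on two distinct branches from $\bB'\sm\bB''$, and these contain incomparable elements of $U$ above $u$.
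\end{proof}

\subsection{A lemma for Boolean algebras}

Grothendieck spaces $C(K)$ of density below $\frakc$ were obtained by forcing in \cite{Bre06,SZ19}. The next lemma uses cardinal characteristics instead, in the spirit of the work of Brian and Dow \cite{BD22} on compact spaces without convergent sequences. The use of an almost disjoint family in its proof is classical, cf. \cite{Hay81}.

\begin{lemma}\label{lemma:grothendieck}
Let $\kappa\ge\max\{\non(\mM),\non(\nN)\}$ satisfy $\cof([\kappa]^\omega,\sub)=\kappa$. Every subalgebra $\aA_0\sub\wp(\Omega)$ of size at most $\kappa$ is contained in a subalgebra $\aA\sub\wp(\Omega)$ of size at most $\kappa$ such that $C(St(\aA))$ is Grothendieck.
\end{lemma}
\begin{proof}
For large $\lambda$, take $N\prec H_\lambda$ of size $\kappa$ such that $\aA_0\cup\{\Omega\}\cup(\kappa+1)\sub N$ and every countable subset of $N$ is contained in a countable element of $N$. One gets $N$ as the union of an elementary $\omega_1$-chain in which each successor term includes a cofinal family of countable subsets of the previous term.

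Elements of $N$ of size at most $\kappa$ are subsets of $N$. Therefore $N$ has non-meager intersection with every non-empty perfect Polish space in $N$, and non-null intersection with every atomless Borel probability space on a Polish space in $N$. Put $\aA=\wp(\Omega)\cap N$.

Suppose that $C(St(\aA))$ is not Grothendieck. Then some weak* null sequence of Radon measures $\mu_n$ with $\|\mu_n\|\le1$ is not relatively weakly compact. By the Dieudonn\'e--Grothendieck theorem (see \cite[Chapter VII]{Die84}), after passing to a subsequence there are $\eps>0$ and pairwise disjoint sets $A_n\in\aA$ with $|\mu_n(A_n)|>3\eps$. Take a countable subalgebra $\bB\in N$ of $\wp(\Omega)$ containing all $A_n$. Passing to a further subsequence, assume that $\nu(B)=\lim_n|\mu_n|(B)$ exists for all $B\in\bB$. The function $\nu$ is finitely additive and bounded by $1$.

We first replace $\seq{A_n}{n\io}$ with a disjoint sequence which belongs to $N$. Let $Q_k$ be the countable discrete set of all pairs $(\seq{B_{k,i}}{i<2^k},c_k)$, where the sets $B_{k,i}\in\bB$ are pairwise disjoint and $c_k\in\{0,1\}^k$. Given a point of $\prod_kQ_k$, call $k$ \textit{good} if for each $i<2^k$ there is $n\ge k$ such that $B_{k,i}=A_n$ and $|\mu_n|(B)<\nu(B)+\eps$ for all $B$ in the finite algebra generated by the sets $B_{j,i'}$ with $j<k$. For each $\sigma\in\{0,1\}^{<\omega}$, the points having a good $k$ with $\sigma\sub c_k$ form a dense open set. Fix a point of $N\cap\prod_kQ_k$ lying in all these sets.

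If the numbers $i_k<2^k$ are chosen uniformly and independently, then $\sum_k\nu(B_{k,i_k})$ has expectation at most $2$. So this sum is finite for some sequence $\seq{i_k}{k\io}\in N$. Take $k_0$ with $\sum_{k\ge k_0}\nu(B_{k,i_k})<\eps$. Put $D_k=\emptyset$ for $k<k_0$, and
\[D_k=B_{k,i_k}\sm\bigcup_{k_0\le j<k}B_{j,i_j}\quad\text{for }k\ge k_0.\]
The disjoint sequence $\seq{D_k}{k\io}$ belongs to $N$, and
\[\tag{1}\text{for every good }k\ge k_0\text{ there is }n\ge k\text{ with }|\mu_n(D_k)|>3\eps-2\eps=\eps.\]
For $E\sub\omega$ with $E\in N$, the set $D(E)=\bigcup_{k\in E}D_k$ belongs to $\aA$.

The sets $E_r=\{k\colon c_k\sub r\}$, for $r\in\{0,1\}^\omega$, have pairwise finite intersections. For comeager many $r$, and hence for uncountably many $r\in N$, the set $E_r$ contains infinitely many good numbers. The closed sets $[D(E_r)]\sm\bigcup_k[D_k]$, for $r\in N$, are pairwise disjoint. So we can fix $r\in N$ such that $E_r$ contains infinitely many good numbers and the corresponding closed set is null for every $|\mu_n|$. Then
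\[\tag{2}\mu_n(D(E))=\sum_{k\in E}\mu_n(D_k)\quad\text{for all }n\io\text{ and }E\in\wp(E_r)\cap N.\]

The right-hand side of (2) defines a continuous function $s_n(E)$ on the Cantor space $\wp(E_r)$. For $m\io$, the set of all $E$ with $|s_n(E)|>\eps/2$ for some $n\ge m$ is open. It is also dense: by (1), adding or removing one large good $k\in E_r$ changes $s_n(E)$ by more than $\eps$ for some $n\ge k$. Some $E\in N$ belongs to all these sets. By (2), $\mu_n(D(E))\not\to0$, a contradiction.
\end{proof}

\section{Main results}

We begin with items (1) and (2) of Main Theorem.

\begin{theorem}\label{theorem:PFA}
Assume \PFA. Every Banach space of density $\omega_1$ has a $c_0$-resolution. In particular, it has a LUR renorming and admits a bounded linear injection into $c_0(\omega_1)$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma:proper} and \PFA, some filter on $\PP_X$ meets all the dense sets of Lemma \ref{lemma:generic}. Apply that lemma with $W=V$, and then Lemma \ref{lemma:LUR}.
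\end{proof}

\begin{theorem}\label{theorem:strength}
The following statements are equiconsistent over \ZFC:
\begin{enumerate}[(a),itemsep=1mm]
\item there is an inaccessible cardinal,
\item every Banach space of density $\omega_1$ has a LUR renorming and admits a bounded linear injection into $c_0(\omega_1)$,
\item every Banach space of density $\omega_1$ has a strictly convex renorming.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\kappa$ be inaccessible. Consider a countable support iteration of length $\kappa$ of proper posets of size less than $\kappa$. Such an iteration is proper and $\kappa$-cc, the cardinal $\kappa$ is inaccessible in each intermediate model, and each subset of $\omega_1$ in the final model $W$ appears in an intermediate model (see \cite{Abr10}).

A normed $\Q$-vector space with underlying set $\omega_1$ is coded by a subset of $\omega_1$. By the usual bookkeeping, we arrange that for every such space $Y\in W$ there is a stage at which $Y$ is present and we force with $\PP_X$, where $X$ is the completion of $Y$ at that stage. This poset is proper by Lemma \ref{lemma:proper}, and it has size less than $\kappa$, since we may take $\theta<\kappa$. By Lemma \ref{lemma:generic}, the completion of $Y$ in $W$ has a $c_0$-resolution in $W$. Every Banach space of density $\omega_1$ in $W$ is isometric to such a completion, so (b) holds in $W$ by Lemma \ref{lemma:LUR}.

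Clearly (b) implies (c). Assume (c), and suppose that some tree $T$ of size $\omega_1$ has at least $\omega_2$ many $\omega_1$-branches. Lemma \ref{lemma:branches} applies to the ideal of families of at most $\omega_1$ branches, so $T$ has (A). By Lemma \ref{lemma:haydon}, the space $C(St(\aA_T))$ contradicts (c). In particular, there are no Kurepa trees. By a theorem of Solovay (see \cite{Jec71}), this implies that $\omega_2$ is inaccessible in $L$.
\end{proof}

We turn to the examples.

\begin{theorem}\label{theorem:ZFC}
There is a tree $T$ of size at most $\min\{\non(\mM),\omega_3\}$ with properties \textup{(A)} and \textup{(B)}. Consequently, $C(St(\aA_T))$ has density at most $\min\{\non(\mM),\omega_3\}$ and has neither a strictly convex nor an SKK renorming.
\end{theorem}
\begin{proof}
The second sentence follows from the first by Lemma \ref{lemma:haydon}. Put $\kappa=\non(\mM)$.

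\medskip
\noindent\textit{Case 1: $\kappa\le\omega_2$.}
Give ordinals the discrete topology. For each infinite $\gamma\le\kappa$ there is a set $\fF_\gamma\sub\gamma^\omega$ of size at most $\kappa$ which meets every countable intersection of dense open sets. For $\gamma=\omega$ this is the definition of $\non(\mM)$, and the property is transferred by bijections. For $\gamma\in\{\omega_1,\omega_2\}$ take $\fF_\gamma=\bigcup_{\omega\le\beta<\gamma}\fF_\beta$. This works because, by closing off, any countably many dense open subsets of $\gamma^\omega$ have dense traces on $\beta^\omega$ for some infinite $\beta<\gamma$.

We define elements $t_\xi\in\omega^{<\omega_1}$, for $\xi<\kappa$, by recursion. If $s\in\kappa^\omega$ and all $t_{s(n)}$ are already defined, put $u_0(s)=\emptyset$ and
\[u_{n+1}(s)=\begin{cases}t_{s(n)}&\text{if }u_n(s)\sub t_{s(n)},\\u_n(s)&\text{otherwise,}\end{cases}\qquad u(s)=\bigcup_{n\io}u_n(s).\]
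There are $\kappa$ tasks: to list $t_\xi{}^\frown n$ for $\xi<\kappa$ and $n\io$, and to list $u(s)$ for $s\in\fF_\kappa$. As $\kappa$ is regular and uncountable, we can assign to the tasks distinct stages below $\kappa$, each larger than all ordinals mentioned in the task. At the remaining stages put $t_\xi=\emptyset$. Let $T=\{t_\xi\colon\xi<\kappa\}$, ordered by inclusion.

Let $\rho\colon T\to\R$ be bounded and non-decreasing. Each set
\[O_m=\Big\{t\in T\colon\sup_{v\ge t}\rho(v)<\rho(t)+2^{-m}\Big\}\]
is upward closed and cofinal in $T$. So the set of $s\in\kappa^\omega$ such that $u_n(s)\in O_m$ for some $n$ is open and dense. Hence $u(s)\in\bigcap_mO_m$ for some $s\in\fF_\kappa$, and $\rho$ is constant on the cone above $u(s)$. Since every node has infinitely many immediate successors, (A) and (B) follow.

\medskip
\noindent\textit{Case 2: $\kappa\ge\omega_3$.}
Take $a_\xi$, $S$, and $A_\delta$ from Theorem \ref{theorem:shelah}. Let $b_\delta$ be the set of proper initial segments of $A_\delta$, and order $R=\bigcup_{\delta\in S}b_\delta$ by end-extension. The sets $b_\delta$ are distinct $\omega_1$-branches of the tree $R$. The map $\iota(t)=\min\{\xi\colon t=a_\xi\}$ is an injection of $R$ into $\omega_3$, and $\iota[b_\delta]\sub\delta$. By Fodor's lemma, Lemma \ref{lemma:branches} applies to the non-stationary ideal on $S$. So $R$ has (A).

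We find a subset of $R$ with (B) by an argument modelled on Shelah's club guessing. The disjoint union of the two trees is then as required. Intersecting $S$ with a club, we may assume that $\bigcup\{t\in R\colon\iota(t)<\xi\}$ is bounded in $\delta$ whenever $\xi<\delta\in S$. Then $\iota[b_\delta]$ is cofinal in $\delta$.

For a club $E\sub\omega_3$ and $v\in R$, let $\pi_E(v)$ be the least element of $E$ greater than $\iota(v)$. Consider the tree
\[R_E=\big\{u\in R\colon\pi_E(v)\le\iota(u)\text{ for all }v\in R\text{ with }v<u\big\}\]
with the order induced from $R$. If $E'\sub E$, then $R_{E'}\sub R_E$.

If $\delta\in S$ is a limit point of $E$, then $b_\delta\cap R_E$ is cofinal in $b_\delta$. Indeed, given $v\in b_\delta$, the ordinal $\xi=\sup_{v'\le v}\pi_E(v')$ belongs to $E\cap\delta$, since $\delta$ has cofinality $\omega_1$. The first $u\in b_\delta$ with $\iota(u)\ge\xi$ is above $v$ and lies in $R_E$.

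Suppose that for each club $E$ some function $\rho_E$ witnesses that $R_E$ fails (B). Then we can build a decreasing sequence of clubs $\seq{E_\alpha}{\alpha<\omega_2}$ such that every $\xi\in E_{\alpha+1}$ has the following closure property: if $u\in R_{E_\alpha}$ and $\iota(u)<\xi$, then $\iota(u')<\xi$ for each of the finitely many immediate successors $u'$ of $u$ in $R_{E_\alpha}$ with $\rho_{E_\alpha}(u')=\rho_{E_\alpha}(u)$.

Let $\delta\in S$ be a limit point of the club $E^*=\bigcap_{\alpha<\omega_2}E_\alpha$. Each $\rho_{E_\alpha}$ is eventually constant on $b_\delta\cap R_{E_\alpha}$. As $|b_\delta|=\omega_1$, there are $u\in b_\delta\cap R_{E^*}$ and $I\sub\omega_2$ of size $\omega_2$ such that, for $\alpha\in I$, this function is constant there from $u$ on. For $\alpha\in I$ let $u_\alpha$ be the next element of $b_\delta\cap R_{E_\alpha}$ after $u$. The definition of $R_{E_\alpha}$ and the closure property give
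\[\pi_{E_\alpha}(u)\le\iota(u_\alpha)<\pi_{E_{\alpha+1}}(u).\]
Hence the nodes $u_\alpha\in b_\delta$, for $\alpha\in I$, are pairwise distinct. This contradicts $|b_\delta|=\omega_1$.
\end{proof}

This proves item (3) of Main Theorem. Item (4) is the case $\kappa=\omega_1$ of the next corollary, since $\cof([\omega_1]^\omega,\sub)=\omega_1$ and separable spaces have LUR renormings.

\begin{corollary}\label{cor:grothendieck}
If $\kappa\ge\max\{\non(\mM),\non(\nN)\}$ and $\cof([\kappa]^\omega,\sub)=\kappa$, then there is a Grothendieck space $C(K)$ of density at most $\kappa$ with neither a strictly convex nor an SKK renorming.
\end{corollary}
\begin{proof}
Take $T$ from Theorem \ref{theorem:ZFC} and apply Lemma \ref{lemma:grothendieck} to $\aA_0=\aA_T$. The resulting space $C(St(\aA))$ contains $C(St(\aA_T))$ as a subspace.
\end{proof}

\begin{remark}
The side-by-side Sacks forcing has the Sacks property, so over a model of \CH\ it forces $\cof(\nN)=\omega_1$, and hence $\non(\mM)=\non(\nN)=\omega_1$. Thus Corollary \ref{cor:grothendieck} implies the main theorem of \cite{MSZ26}. It also applies with $\kappa=\omega_1$ in the iterated Sacks and Miller models, while Theorem \ref{theorem:ZFC} gives a positive answer to Question in the Cohen model (see \cite[Section 11]{Bla10}).
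\end{remark}

\section{Concluding remarks}

\subsection{Cardinal characteristics of the continuum}

In \cite{MSZ26}, the symbols $\fraksc$, $\frakskk$, and $\frakwmlur$ denote the least weight of a compact space $K$ such that $C(K)$ has no strictly convex, no SKK, and no weakly midpoint locally uniformly rotund renorming, respectively. The last property lies between LUR and strict convexity. Since \PFA\ implies $\frakc=\omega_2$, Theorems \ref{theorem:PFA} and \ref{theorem:ZFC} give the following.

\begin{corollary}
In \ZFC, each of $\frakwmlur$, $\fraksc$, and $\frakskk$ is at most $\min\{\non(\mM),\omega_3\}$. Under \PFA, all three are equal to $\omega_2$.
\end{corollary}

So these cardinals can exceed $\omega_1$, and they have a \ZFC\ upper bound in Cicho\'n's diagram. This answers \cite[Questions 5.4 and 5.7]{MSZ26} affirmatively. Under $\MA+\frakc>\omega_3$ all three are smaller than $\frakc$, which answers \cite[Question 5.5]{MSZ26} negatively. In fact, ccc extensions of $L$ contain Kurepa trees, so by the proof of Theorem \ref{theorem:strength} the theory $\MA+\neg\CH$ is consistent with $\fraksc=\omega_1$.

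\subsection{Open questions}

One density is left undecided by our results.

\begin{question}
Does \ZFC\ prove that some Banach space of density $\omega_2$ has no strictly convex renorming, or no SKK renorming?
\end{question}

By Theorem \ref{theorem:ZFC}, a model without such spaces must satisfy $\non(\mM)\ge\omega_3$.

The lower bound in Theorem \ref{theorem:strength} uses property (A), and therefore concerns strict convexity only.

\begin{question}
Is it consistent, relative to \ZFC\ alone, that every Banach space of density $\omega_1$ has an SKK renorming?
\end{question}

\begin{thebibliography}{99}

\bibitem{Abr10} U. Abraham, \textit{Proper forcing}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{Bla10} A. Blass, \textit{Combinatorial cardinal characteristics of the continuum}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{Bou80} J. Bourgain, \textit{$l^\infty/c_0$ has no equivalent strictly convex norm}, Proc. Amer. Math. Soc. 78 (1980), 225--226.

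\bibitem{Bre06} C. Brech, \textit{On the density of Banach spaces $C(K)$ with the Grothendieck property}, Proc. Amer. Math. Soc. 134 (2006), 3653--3663.

\bibitem{BD22} W. Brian, A. Dow, \textit{Small cardinals and small Efimov spaces}, Ann. Pure Appl. Logic 173 (2022).

\bibitem{Die84} J. Diestel, \textit{Sequences and Series in Banach Spaces}, Springer, 1984.

\bibitem{Eis10} T. Eisworth, \textit{Successors of singular cardinals}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{GK11} J. Garbuli\'nska, W. Kubi\'s, \textit{Remarks on Gurari\u{\i} spaces}, Extracta Math. 26 (2011); arXiv:1111.5840.

\bibitem{Hay81} R. Haydon, \textit{A non-reflexive Grothendieck space that does not contain $l_\infty$}, Israel J. Math. 40 (1981), 65--73.

\bibitem{Hay90} R. Haydon, \textit{A counterexample to several questions about scattered compact spaces}, Bull. London Math. Soc. 22 (1990), 261--268.

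\bibitem{Hay99} R. Haydon, \textit{Trees in renorming theory}, Proc. London Math. Soc. 78 (1999), 541--584.

\bibitem{HJNR00} R. Haydon, J.E. Jayne, I. Namioka, C.A. Rogers, \textit{Continuous functions on totally ordered spaces that are compact in their order topologies}, J. Funct. Anal. 178 (2000), 23--63.

\bibitem{HS12} N. Hindman, D. Strauss, \textit{Algebra in the Stone--\v{C}ech Compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{Jec71} T. Jech, \textit{Trees}, J. Symbolic Logic 36 (1971), 1--14.

\bibitem{MSZ26} T. Manev, D. Sobota, L. Zdomskyy, \textit{A small Banach space $C(K)$ without nice renormings}, preprint (2026), arXiv:2606.13294.

\bibitem{MOT97} A. Molt\'o, J. Orihuela, S. Troyanski, \textit{Locally uniformly rotund renorming and fragmentability}, Proc. London Math. Soc. 75 (1997), 619--640.

\bibitem{MOTV09} A. Molt\'o, J. Orihuela, S. Troyanski, M. Valdivia, \textit{A Nonlinear Transfer Technique for Renorming}, Lecture Notes in Math. 1951, Springer, 2009.

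\bibitem{Nee14} I. Neeman, \textit{Forcing with sequences of models of two types}, Notre Dame J. Form. Log. 55 (2014), 265--298.

\bibitem{Raj99} M. Raja, \textit{On locally uniformly rotund norms}, Mathematika 46 (1999), 343--358.

\bibitem{She91} S. Shelah, \textit{Reflecting stationary sets and successors of singular cardinals}, Arch. Math. Logic 31 (1991), 25--53.

\bibitem{SZ19} D. Sobota, L. Zdomskyy, \textit{Convergence of measures in forcing extensions}, Israel J. Math. 232 (2019), 501--529.

\bibitem{Tod84} S. Todor\v{c}evi\'c, \textit{A note on the proper forcing axiom}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 209--218.

\bibitem{Tod06} S. Todor\v{c}evi\'c, \textit{Biorthogonal systems and quotient spaces via Baire category methods}, Math. Ann. 335 (2006), 687--715.

\end{thebibliography}

\end{document}
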